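\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\bR}{\mathbf R}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fg}{\mathfrak g}
\newcommand{\eps}{\varepsilon}
\newcommand{\kp}{\kappa^{\mathrm{pt}}}
\newcommand{\hkp}{\hat\kappa^{\mathrm{pt}}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}
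\DeclareMathOperator{\diam}{diam}

\title{Summing the BPHZ expansion of subcritical scalar measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bruned and Hou identified the BPHZ renormalised cumulant expansion of a polynomial field theory, as a formal series, with the expansion of a measure with explicit counterterms. We show that this measure converges when the cut-off is removed and that the series determines the limit. The result holds in every dimension, for every covariance $(1-\Delta)^{-s}$ and every polynomial interaction bounded from below for which the model is subcritical, whatever the order of the divergences. On a torus, the partition function is the Borel--Le Roy sum of its expansion at all positive couplings. At small coupling we also remove the volume cut-off. The limit is non-Gaussian and Euclidean invariant, its cumulants are summable and decay exponentially, and it is reflection positive if $s\le1$. The fractional $\Phi^4$ measure serves as an example.
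\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Some history on renormalised expansions and measures}

The BPHZ procedure removes the ultraviolet divergences of Feynman diagrams by recursive subtraction; see \cite{CK} for its Hopf algebra and \cite{Hai} for an analytic account. Building on \cite{BK}, Bruned and Hou \cite{BH} transferred the procedure from diagrams to multi-indices. They proved that it amounts to an explicit change in the coefficients of the potential, provided that no higher-order Taylor subtraction is needed. Berglund, Klose and Tapia \cite{BKT} applied this framework to $\Phi^4_{4-\epsilon}$. Bruned, Laubie and Minguella \cite{BLM} then allowed legs, derivatives and subtractions of any order, and related the counterterms to the Polchinski flow. All these results concern formal power series.

Whether the series describes a measure is a separate question. Borel summability is classical for $\Phi^4_2$ \cite{EMS} and $\Phi^4_3$ \cite{MS}. Near criticality the number of counterterms is unbounded, and the main results there come from stochastic quantisation, starting with the a priori bounds of \cite{CMW}. Duch, Gubinelli and Rinaldi \cite{DGR} proved tightness of the lattice approximations of fractional $\Phi^4_3$ for all subcritical exponents and all couplings, leaving open the uniqueness and rotation invariance of the limit. Duch and Gubinelli \cite{DG} proved a mass gap for weakly coupled fractional $\Phi^4_2$ when Wick ordering suffices, leaving open the rest of the subcritical range. We know of no summability result for these models that reaches arbitrarily close to criticality.

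\subsection{Results and motivation}

Let $d\ge1$, let $P$ be a real monic polynomial of even degree $p\ge4$, and let $X$ be the centred Gaussian field with covariance $K=(1-\Delta)^{-s}$ on $\Lambda=(\R/\ell\mathbb Z)^d$, where $\ell\ge1$ is an integer. Set $\nu=\max(d/2-s,0)$ and $q=p/2-1$. Our only assumption is subcriticality:
\begin{equation}\label{sub}
p\nu<d,\qquad\text{that is,}\qquad s>d/2-d/p .
\end{equation}
Fix a real, smooth, radial function $\rho$ of integral one, supported in the unit ball. Put $\rho_\eps=\eps^{-d}\rho(\cdot/\eps)$ and $X_\eps=\rho_\eps*X$. Let $V_\eps$ be $\lambda\int P(\phi)$ plus its BPHZ counterterms (Definition \ref{def:v}). When only zeroth-order subtractions contribute, these are the counterterms of \cite{BH} (Proposition \ref{prop:BH}). We study
\[
\cZ_\eps(\lambda,\varphi)=\E\,e^{-V_\eps(\varphi+X_\eps)}
\]
and the law $\mathbb P_{\eps,\ell,\lambda}$ of $X$ under the weight $e^{-V_\eps(X_\eps)}/\cZ_\eps(\lambda,0)$. The main theorem of \cite{BH} computes the formal expansion of $\log\cZ_\eps(\lambda,0)$ at fixed $\eps$. We turn it into a statement about functions and measures without cut-off.
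\begin{itemize}
\item On a fixed torus and for \emph{every} $\lambda>0$, both $\cZ_\eps$ and $\mathbb P_{\eps,\ell,\lambda}$ converge as $\eps\to0$ (Theorem \ref{thm:torus}). The limit $\cZ$ is holomorphic in $|\arg\lambda|<p\pi/4$. It is recovered from its BPHZ series $\sum f_n\lambda^n$ by
\begin{equation}\label{borel}
f(\lambda)=\int_0^\infty e^{-t}\,\mathcal B(\lambda t^q)\,dt,\qquad \mathcal B(t)=\sum_{n\ge0}\frac{f_n}{(qn)!}\,t^n,
\end{equation}
where $f=\cZ(\cdot,\varphi)$ and $\mathcal B$ is continued analytically along $[0,\infty)$. For $p=4$ this is ordinary Borel summation.
\item For small $\lambda$, the cumulant expansion itself is summable, uniformly in $\eps$ and $\ell$, and both cut-offs can be removed (Theorem \ref{thm:plane}). The limit is non-Gaussian, Euclidean invariant and exponentially clustering. It is reflection positive if $s\le1$.
\end{itemize}
The exponent $q$ cannot be lowered in general (Remark \ref{rem:sharp}). At $p\nu=d$ the counterterms form an infinite series, and $\Phi^4_4$ is trivial \cite{ADC}. We do not treat large couplings in infinite volume, nor do we compare our limit with lattice limits.

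\subsection{Overview of the method}

We write $\lambda=\sigma^p$ and $\psi=\sigma\phi$, so that the leading interaction is $\int\psi^p$ and the fluctuations have size $\sigma$. Complex scaling is a classical tool for summability, see \cite{EMS}. We then integrate the fluctuations scale by scale. This uses a finite range decomposition \cite{Bau}, inductive power counting \cite{Pol}, and polymer activities with large field weights \cite{BY,BDH,Bry}. As in \cite{BCG}, perturbation theory is pushed to a high order $M$. Each step multiplies the remainder by a constant independent of $M$, which a large $M$ absorbs. No relevant part is therefore extracted from the remainder, and supremum norms suffice.

The main new point is that this bound survives when the Gaussian law of each mode is replaced by a \emph{complex} measure with the same first $M$ moments. Bent contours then give the analytic continuation, truncated contours give approximations that are holomorphic in full discs, and interpolating between the two gives the factorial remainder estimate. Convergence and Euclidean invariance follow from the uniqueness of the sum, so they only have to be checked order by order.

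Section \ref{sec:pert} defines the counterterms and bounds each order. Section \ref{sec:complex} introduces the complex measures and the weights, and Section \ref{sec:rg} proves the multiscale bound. The two theorems are proved in Section \ref{sec:main} and applied to $\Phi^4$ in Section \ref{sec:ex}.

\section{Effective densities and BPHZ renormalisation}\label{sec:pert}

Set $r=d(p-1)^2$, $L=2^{d+3}$ and $\|\psi\|_{C^r}=\max_{l\le r}\sup|\nabla^l\psi|$. The interaction lives on a set $\Omega\subset\Lambda$. The theorems concern $\Omega=\Lambda$, but to prove reflection positivity we also allow
\begin{equation}\label{slab}
\Omega=\{x:\dist(x_1,\tfrac\ell2\mathbb Z)>2\eps\}.
\end{equation}

\subsection{The renormalised action}

A \emph{density} is a formal series $u(x,\phi)=\sum_{n\ge1}\lambda^nu^n(x,\phi)$ with $u^n=\sum_{n-1\le E\le pn/2}u^{n,E}$, where $u^{n,E}(x,\cdot)$ is a continuous polynomial on $C^d(\Lambda)$ of degree at most $pn-2E$. The indices $n$ and $E$ count vertices and edges. For a regular centred Gaussian field $\zeta$ with covariance $C$, define
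\begin{multline}\label{R}
(\cR_Cu)^n(x,\phi)=\sum_{m\ge1}\frac{(-1)^{m-1}}{(m-1)!}\sum_{n_1+\dots+n_m=n}\frac{n_1}{n}\\
\times\int\E^c\big[u^{n_1}(x,\phi+\zeta);u^{n_2}(y_2,\phi+\zeta);\dots;u^{n_m}(y_m,\phi+\zeta)\big]\,dy .
\end{multline}
The cumulant $\E^c$ is the sum of the Wick contractions that connect the $m$ factors. The edge number of a term is the sum of those of its factors plus the number of contractions. With $U=\int u\,dx$, formula \eqref{R} says that $\lambda\partial_\lambda\cR_Cu=\E[(\lambda\partial_\lambda u)e^{-U}]/\E[e^{-U}]$. Hence, as formal series,
\begin{equation}\label{semi}
\int\cR_Cu(x,\phi)\,dx=-\log\E\,e^{-U(\phi+\zeta)},\qquad \cR_{C+C'}=\cR_C\cR_{C'} .
\end{equation}

As in \cite{BH}, the degree is $\deg(n,E)=d(n-1)-2\nu E$. We call $(n,E)$ \emph{divergent} if $E\ge1$ and $\deg(n,E)\le0$, and then put $h=\lfloor-\deg(n,E)\rfloor$. By \eqref{sub} and $2E\le pn$, a divergent pair satisfies
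\begin{equation}\label{div}
n\le d/(d-p\nu),\qquad h<d,\qquad pn-2E<p .
\end{equation}
Fix a smooth radial $\chi$, equal to $1$ on $|y|\le1/4$ and supported in $|y|<1/2$. Put $\chi^0=1$, and $\chi^a(y)=y^a\chi(y)$ for $a\ne0$. For a $k$-linear form $F(x;\cdot)$, let
\[
\cT_hF(x,\phi)=\sum_{|a_1|+\dots+|a_k|\le h}F\big(x;\chi^{a_1}(\cdot-x),\dots,\chi^{a_k}(\cdot-x)\big)\prod_{l=1}^k\frac{\partial^{a_l}\phi(x)}{a_l!}.
\]
This extends linearly to a projection on polynomials. Let $K_\eps$ be the covariance of $X_\eps$.

\begin{definition}\label{def:v}
The renormalised action is $V_\eps=\int v\,dx$, where $v^{1,0}=1_\Omega(x)P(\phi(x))$,
\[
v^{n,E}=-\cT_h(\cR_{K_\eps}v-v)^{n,E}\quad\text{for divergent }(n,E),
\]
and all other coefficients vanish.
\end{definition}

This is Bogoliubov's recursion, since the right-hand side only involves smaller edge numbers. It enforces the BPHZ condition $\cT_h(\cR_{K_\eps}v)^{n,E}=0$ on divergent pairs. The terms with $n=1$ perform the Wick ordering, and $v(x,\cdot)=0$ for $x\notin\Omega$.

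We now recall the main theorem of \cite{BH}, for $\ell=1$. For a multi-index $z^\beta=\prod z_k^{\beta(k)}$ and a polynomial $Q(t)=\sum\alpha_kt^k$, put
\[
\hat S(z^\beta)=\prod\beta(k)!,\qquad S(z^\beta)=\prod\beta(k)!\,k!^{\beta(k)},\qquad \Upsilon^\alpha[z^\beta]=\prod(-\alpha_k)^{\beta(k)} .
\]
Let $\langle z^\beta,z^{\beta'}\rangle=S(z^\beta)1_{\beta=\beta'}$ and $\mathsf D=\sum z_{k+1}\partial_{z_k}$. Write $\Pi$, $\mathcal A$ and $\hat M$ for the valuation with kernel $K_\eps$, the twisted antipode and the BPHZ map of \cite{BH}. The theorem states that
\begin{equation}\label{BHthm}
\log\E\exp\Big(-\int\sum_k(\alpha_k+\gamma_k)\,{:}X_\eps^k{:}\Big)=-\alpha_0+\sum_\beta\frac{\Upsilon^\alpha[z^\beta]}{\hat S(z^\beta)}\,\Pi\hat Mz^\beta
\end{equation}
as formal series, where
\[
\gamma_k=-\sum_{\deg z^\beta\le0}\ \sum_{\beta'}\Pi\mathcal A(z^\beta)\,\frac{\langle\mathsf D^kz^\beta,z^{\beta'}\rangle}{k!\,\hat S(z^{\beta'})S(z^\beta)}\,\Upsilon^\alpha[z^{\beta'}].
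\]

\begin{proposition}\label{prop:BH}
Let $\ell=1$, $\Omega=\Lambda$ and $(2p-2)\nu<d+2$. Then $V_\eps(\phi)=\int\sum_k(\alpha_k+\gamma_k)\,{:}\phi^k{:}$ with $Q=\lambda P$.
\end{proposition}

\begin{proof}
Terms of $v$ with $n=1$ contain no derivative. A term with $n\ge2$ and at least two fields has degree at least $d-(2p-2)\nu>-2$, so it contains at most one derivative. The coefficients of $v$ are constant in $x$, so all terms with derivatives integrate to zero. Thus each $\int v^{n,E}$ is the integral of a polynomial in $\phi(x)$. By the BPHZ condition, the divergent coefficients of $\log\E e^{-V_\eps(t+X_\eps)}$ vanish for every constant $t$. By induction on $E$, this determines polynomial counterterms indexed by divergent pairs. It suffices to check the same condition for the action in \eqref{BHthm}.

The substitution $z_k\mapsto-Q^{(k)}(t)$ turns $\mathsf D$ into $\partial_t$. Taylor's formula therefore gives
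\[
\gamma_Q(t):=\sum_k\gamma_kt^k=-\sum_{\deg z^\beta\le0}\frac{\Pi\mathcal A(z^\beta)}{S(z^\beta)}\prod_k\big(-Q^{(k)}(t)\big)^{\beta(k)} .
\]
These terms are indexed by divergent pairs, and remain so after Wick ordering, which only adds edges. Moreover $\gamma_{Q(t+\cdot)}=\gamma_Q(t+\cdot)$. So \eqref{BHthm}, applied to $Q(t+\cdot)$, computes the cumulant expansion in the background $t$. Its divergent coefficients vanish, because the definition of $\mathcal A$ gives $\Pi\hat Mz^\beta=0$ when $\deg z^\beta\le0$.
\end{proof}

The extra condition in this proposition is not assumed anywhere else.

\subsection{Decomposition into scales and modes}

For $j\ge1$, the \emph{$j$-blocks} are the closed cubes of the grid $L^{-j}\mathbb Z^d$. A \emph{$j$-polymer} $Y$ is a set of $j$-blocks, identified with its union, and $|Y|$ is its number of blocks. Two sets \emph{touch} if they intersect. We write $Y^*$ for the set of $j$-blocks touching $Y$, and $Y^+$ for the neighbourhood of $Y$ of radius $L^{-j}/4$ in the maximum norm. A connected polymer of $n$ blocks is covered by a walk of at most $2n$ blocks. Hence at most $9^{dn}$ such polymers contain a given block.

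Fix an integer $M\ge\max(2,d/(d-p\nu))$, to be chosen in Proposition \ref{prop:rg}, and an angle $\theta\in(\frac\pi4-\frac\pi{2p},\frac\pi4)$. Constants $C,c>0$ may depend on $d,s,P,\rho,\chi,\theta$ and $M$. Unless stated otherwise, they depend on nothing else.

\begin{lemma}\label{lem:modes}
For small $\eps$ there is $N\ge2$ with $c\le\eps L^N\le1/64$ such that $X_\eps$ has the law of $\sum_{j=1}^N\zeta_j$, where $\zeta_j=\sum_B\sum_{i\ge1}t_{B,i}\,e_{B,i}$. Here $B$ runs over the $j$-blocks, the $t_{B,i}$ are independent standard Gaussians, and the $e_{B,i}$ are real functions. Each $\zeta_j$ is stationary, with covariance $C_j$, and for $|a|\le r$,
\[
|\partial^ae_{B,i}(x)|\le Ci^{-3}L^{j(\nu+|a|)}e^{-cL^j\dist(x,B)},\qquad|\partial^aC_j(x)|\le CL^{j(2\nu+|a|)}e^{-cL^j\dist(x,0)} .
\]
For $j\ge2$, $e_{B,i}$ is supported in $B^+$, and $C_j$ in the ball of radius $L^{-j}/(16M)$. As $\eps\to0$, with $\ell$ fixed or $\ell\to\infty$, each $C_j$ converges locally in $C^r$. The limit is independent of $\rho$, and radial in the second case.
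\end{lemma}

\begin{proof}
We work on $\R^d$ and periodise at the end. Let $f(y)=(\sin y/y)^m$ with $m$ large in terms of $d,p,s$, and let $\langle k\rangle=(1+k\cdot k)^{1/2}$. As in \cite{Bau}, write
\[
\langle k\rangle^{-2s}=c_0\int_0^\infty\tau^{2s-1}f(\tau\langle k\rangle)^2\,d\tau .
\]
By the Paley--Wiener theorem, the kernel $f_\tau$ of $f(\tau\langle k\rangle)$ is supported in the ball of radius $m\tau$. Let $\tau_j=L^{-j}/(64mM)$, and define $N$ by $\tau_{N+1}<\eps\le\tau_N$. For $2\le j\le N$, let $g_j(x)$ be the function $\tau\mapsto c_0^{1/2}\tau^{s-1/2}\rho_\eps*f_\tau(x)$, viewed in $L^2(\tau_{j+1},\tau_j)$ if $j<N$ and in $L^2(0,\tau_N)$ if $j=N$. Plancherel's formula gives $\|\partial^a\rho_\eps*f_\tau\|_{L^2}\le C\max(\tau,\eps)^{-d/2-|a|}$, so that $\|\partial^ag_j\|_{L^2}\le CL^{j(\nu+|a|)}$ for $|a|<m-d$.

The part $\tau>\tau_2$ of the symbol is $c_0\langle k\rangle^{-2s}G(\tau_2\langle k\rangle)$, where $G(y)=\int_y^\infty\tau^{2s-1}f(\tau)^2d\tau$. For $\Re y\ge\tau_2/2$ we have $G(\Re y)\asymp(\Re y)^{2s-2m}$, and $|G'(y)|\le C|y|^{2s-2m-1}$ if $|\Im y|\le1$. So $\Re G>0$ in a thin half-strip. The square root of this part of the symbol is therefore holomorphic and $O(|k|^{-m})$ in a tube around $\R^d$. Its kernel decays exponentially, together with its derivatives of order less than $m-d$. Let $g_1$ be this kernel convolved with $\rho_\eps$.

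Let $\zeta_B$ be the convolution of $g_j$ with white noise restricted to the $j$-block $B$, using independent noises for different scales. Let $x_B$ be the centre of $B$, and put $\tilde\zeta(y)=L^{-j\nu}e^{c\langle y\rangle}\zeta_B(x_B+L^{-j}y)$ and $\mathcal H=1+|y|^2-\Delta$. For small $c$ we have $\E\|\mathcal H^{r+3d}\tilde\zeta\|_{L^2}^2\le C$. The $i$-th eigenvalue of $\mathcal H$ is of order $i^{1/d}$. Hence the covariance of $\tilde\zeta$ in the Hilbert space $\operatorname{Dom}\mathcal H^r\subset C^r$ has $i$-th eigenvalue at most $Ci^{-6}$. Its Karhunen--Lo\`eve expansion provides the $e_{B,i}$, which vanish wherever $\zeta_B$ vanishes almost surely. The bound on $C_j$ follows from the bound on the modes. Finally, for $j<N$, $C_j$ is the periodisation of $\rho_\eps*\rho_\eps$ convolved with a fixed radial function, which gives the convergence.
\end{proof}

\subsection{Power counting}

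Let $u_N=v$ and $u_{j-1}=\cR_{C_j}u_j$, so that $u_0=\cR_{K_\eps}v$. For $j\ge1$ we have $u_j=\cR_{C_{j+1}+\dots+C_N}v$. Thus
\begin{equation}\label{range}
u_j^n(x,\phi)\text{ depends only on $\phi$ within distance }nL^{-j-1}/(16M)\text{ of }x .
\end{equation}
Choose $\nu'\in(\nu,d/p)$ and put $\deg'(n,E)=d(n-1)-2\nu'E$ and $\delta=d/p-\nu'>0$. We take $\nu'$ so close to $\nu$ that $\deg'>0$ whenever $\deg>0$, and $h<-\deg'<h+1$ for divergent pairs. Only finitely many pairs constrain this choice, which is independent of $M$.

Let $\|\phi\|_j=\max_{|a|\le d}L^{-j|a|}\|\partial^a\phi\|_\infty$. For a polynomial $F$, let $\|F\|_j$ be the supremum of $|F(x,\phi)|$ over $x$ and $\|\phi\|_j\le1$. This norm increases with $j$, and by polarisation it controls the multilinear forms of $F$.

\begin{proposition}\label{prop:pc}
For $1\le j\le N$,
\begin{equation}\label{pc}
\|u_j^{n,E}\|_j\le C_nL^{-j\deg'(n,E)} .
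\end{equation}
Moreover, the following limits exist as $\eps\to0$ and are independent of $\rho$.
\begin{enumerate}
\item[(i)] For fixed $\ell$ and $\Omega=\Lambda$: the limit of $\int u_0^n(x,\varphi)\,dx$, for $\varphi\in C^r(\Lambda)$.
\item[(ii)] For $\ell\to\infty$: the limits of $u_0^n(x,0)$ for $x_1\ne0$, and of $\int(u_0^n(x,\varphi)-u_0^n(x,0))\,dx$ for $\varphi\in C_c^r(\R^d)$. They are Euclidean invariant, and the same for both choices of $\Omega$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use induction on $E$, the case $E=0$ being clear. Constants may depend on $n$. Let $w_j=(u_{j-1}-u_j)^{n,E}$. Each of its terms in \eqref{R} contains a contraction, so its factors have fewer than $E$ edges. By \eqref{range}, in a contraction between the factors at $y$ and $y'$ we may cut off the two variables of $C_j$ at distance $O(L^{-j})$ from these points. Since $r>3d$, a Fourier expansion at scale $L^{-j}$ writes the result as $\sum_lc_l\,\phi_l\otimes\phi_l'$, with
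\[
\|\phi_l\|_j,\ \|\phi'_l\|_j\le1,\qquad\sum_l|c_l|\le CL^{2j\nu'}e^{-cL^j\dist(y,y')} .
\]
The contractions connect the factors, so the $m-1$ integrations give $CL^{-jd(m-1)}$. Adding the exponents yields
\begin{equation}\label{onestep}
\|w_j\|_j\le CL^{-j\deg'(n,E)} .
\end{equation}
If $\deg>0$, then $u_j^{n,E}=\sum_{j'>j}w_{j'}$, and \eqref{pc} follows. For a divergent pair, Definition \ref{def:v} gives
\begin{equation}\label{split}
u_j^{n,E}=\sum_{j'>j}(1-\cT_h)w_{j'}-\sum_{j'\le j}\cT_hw_{j'} .
\end{equation}
As $n\le M$, for $j'\ge2$ the form $w_{j'}$ only sees the ball of radius $L^{-j'}/8$ around $x$. We may therefore cut off its arguments at that scale. In particular its value on $\chi^{a_1}(\cdot-x),\dots,\chi^{a_k}(\cdot-x)$ is at most $CL^{-j'\sum|a_l|}\|w_{j'}\|_{j'}$, which also holds trivially for $j'=1$. Hence
\[
\|\cT_hw_{j'}\|_j\le CL^{(j-j')h}\|w_{j'}\|_{j'}\qquad(j'\le j).
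\]
Now let $j'>j$ and $\|\phi\|_j\le1$, and expand $\phi$ at $x$ to order $h<d$. After the cut-off, the term of order $l$ has $j'$-norm at most $CL^{-(j'-j)l}$, and the remainder has $j'$-norm at most $CL^{-(j'-j)(h+1)}$. The operator $1-\cT_h$ removes the products of total order at most $h$, so
\[
\|(1-\cT_h)w_{j'}\|_j\le CL^{-(j'-j)(h+1)}\|w_{j'}\|_{j'} .
\]
Since $h<-\deg'<h+1$, both sums in \eqref{split} are geometric, and we obtain \eqref{pc}.

The same induction shows that $u_j^{n,E}(x,\phi)$ converges for fixed $j\ge1$, $\phi$ and $x$, with $x_1\ne0$ in case \eqref{slab}. Indeed, $1_\Omega(x)\to1$ and the $C_j$ converge, and all sums and integrals above are dominated by the bounds just given. The limits obey a recursion that involves neither $\rho$ nor $\Omega$, and that is Euclidean covariant when $\ell\to\infty$. One more application of \eqref{R} gives (i) and (ii). In (ii) the integrand is dominated by $Ce^{-c\dist(x,\operatorname{supp}\varphi)}$.
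\end{proof}

\section{Complex fluctuations and large fields}\label{sec:complex}

\subsection{The rescaled field}

From now on $\psi\in C^r(\Lambda,\mathbb C)$. For a density $u$ and $S\subset\Lambda$, put
\[
u(S,\psi)=\int_Su(x,\psi/\sigma)\,dx\,\Big|_{\lambda=\sigma^p} .
\]
The part of degree $k$ of $u^{n,E}$ contributes to the order $l=pn-k\ge2E\ge2(n-1)$ in $\sigma$. So $u(S,\psi)$ is a formal power series in $\sigma$, and its orders below $M$ only involve $n\le M$. The series $v(S,\psi)$ is a polynomial. The constant term of $u_j(S,\psi)$ is
\[
I(S,\psi)=\int_{S\cap\Omega}\psi^p .
\]
With $a_j=L^{jd(1-1/p)}$, define
\[
\cN_j(S,\psi)=a_j\int_S\big(1_\Omega|\psi|+L^{-jr}|\nabla^r\psi|\big).
\]

\begin{lemma}\label{lem:coef}
Let $B$ be a $j$-block and $1\le l<M$. The coefficient of $\sigma^l$ in $u_j(B,\psi)$ depends only on $\psi|_{B^+}$, and its modulus is at most $CL^{-j\delta l}(1+\cN_j(B^+,\psi))^{pM}$. For $j=N$ and every $l\ge1$, its modulus is also at most
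\[
CL^{-N\delta l}\Big(1+\int_{B\cap\Omega}|\psi|^p+\cN_N(B,\psi)\Big).
\]
\end{lemma}

\begin{proof}
Rescale $B$ to a unit cube and multiply $\psi$ by $L^{-jd/p}$. This preserves $\int|\psi|^p$ and turns $\cN_j$ into $\int(1_\Omega|\psi|+|\nabla^r\psi|)$. The box $B\cap\Omega$ contains the middle half of $B$. By the Poincar\'e and Sobolev inequalities, $\cN_j(B^+,\psi)$ controls the $C^d(B^+)$ norm of the rescaled field. By \eqref{range} and \eqref{pc}, the part of degree $k$ of $u_j^{n,E}$ carries the factor $L^{-j(d+\deg'-kd/p)}$. This is at most $L^{-j\delta l}$ because $2E\le l=pn-k$, which proves the first bound.

For $j=N$ and $l\ge1$, the coefficient is a sum of integrals over $B\cap\Omega$ of local monomials. By \eqref{div}, these have at most $p-1$ fields and fewer than $d$ derivatives. Testing \eqref{pc} on cut-off monomials bounds their rescaled coefficients by $CL^{-N\delta l}$. On the rescaled box, the Gagliardo--Nirenberg inequality \cite{Nir} reads
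\[
\|\nabla^d\psi\|_{L^{p-1}}\le C\|\nabla^r\psi\|_{L^1}^{\vartheta}\|\psi\|_{L^p}^{1-\vartheta}+C\|\psi\|_{L^p},\qquad\vartheta=\frac dr,\quad\frac1{p-1}=\vartheta+\frac{1-\vartheta}p .
\]
Young's inequality then gives $\|\psi\|_{W^{d,p-1}}^{p-1}\le C(1+\|\psi\|_{L^p}^p+\|\nabla^r\psi\|_{L^1})$. We conclude by H\"older's inequality.
\end{proof}

\subsection{Admissible measures}

Let $\fg$ be the standard Gaussian law on $\R$, let $\fc=\cos(2\theta)/8$, and let $0<D_0\le D$ be two parameters. The small parameter at scale $j$ is
\[
b_j=DL^{-j\delta}.
\]

\begin{definition}
Let $|\sigma|\le D$, and let $\mu=(\mu_i)_{i\ge1}$ be complex measures on $\mathbb C$. The pair $(\sigma,\mu)$ is \emph{admissible} if
\begin{enumerate}
\item[(A1)] $\int t^l\,d\mu_i=\int t^l\,d\fg$ for $0\le l\le M$;
\item[(A2)] $\prod_i\int\exp\big(\fc\,i^{-2}(1+|t|^2)\big)\,d|\mu_i|\le e^3$;
\item[(A3)] $|\Im\sigma t|^p\le i^p(D^p+D_0^p|t|^2)$ on the support of $\mu_i$.
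\end{enumerate}
\end{definition}

We write $\E_\mu$ for the integral against the product measure that gives each $t_{B,i}$ the law $\mu_i$. This product exists: by (A1) and (A2), the densities of the finite products with respect to $\bigotimes|\mu_i|/\|\mu_i\|$ form a bounded martingale. Put
\[
\xi_B=\sigma\sum_it_{B,i}e_{B,i},\qquad\xi_j=\sum_{j\text{-blocks }B}\xi_B,\qquad\Theta_B=\sum_ii^{-2}(1+|t_{B,i}|^2)\ge1 .
\]
Functions of disjoint sets of modes factorise under $\E_\mu$. If $F$ depends only on the modes of a set $S$ of blocks, then (A2) gives
\begin{equation}\label{int}
|F|\le\exp\Big(\fc\sum_{B\in S}\Theta_B\Big)\quad\Longrightarrow\quad|\E_\mu F|\le e^{3|S|} .
\end{equation}
By Lemma \ref{lem:modes}, (A3) and H\"older's inequality, for a $j$-block $B$ and $|a|\le r$,
\begin{equation}\label{xi}
\begin{aligned}
|\partial^a\xi_B(x)|&\le CDL^{j(\nu+|a|)}e^{-cL^j\dist(x,B)}\,\Theta_B^{1/2},\\
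|\Im\xi_B(x)|&\le CL^{j\nu}e^{-cL^j\dist(x,B)}\,(D^p+D_0^p\Theta_B)^{1/p} .
\end{aligned}
\end{equation}
The quantity to be bounded is
\begin{equation}\label{Zmu}
\cZ_\eps(\sigma,\mu,\varphi)=\E_\mu\exp\big(-v(\Lambda,\sigma\varphi+\xi_1+\dots+\xi_N)\big).
\end{equation}
For $\sigma>0$ and $\mu_i=\fg$, it equals $\cZ_\eps(\sigma^p,\varphi)$.

\subsection{Weights}

Since $p$ is even, there is $\omega>0$ with $\Re z^p+\omega|\Im z|^p\ge|z|^p/2$ on $\mathbb C$. Put $\omega_j=\omega(1+1/j)$ and
\[
W_j(S,\psi)=\exp\int_S\Big[1_\Omega\big(\Re\psi^p+\omega_j|\Im\psi|^p-a_j|\psi|\big)+a_jL^{-jr}|\nabla^r\psi|+4L^{jd}\Big].
\]
Applying $y^p/4+4\ge2y$ to $y=L^{-jd/p}|\psi|$, we get
\begin{equation}\label{Wlow}
\log W_j(S,\psi)\ge\cN_j(S,\psi)+\frac14\int_{S\cap\Omega}|\psi|^p .
\end{equation}
In particular $W_j\ge1$, and $W_j$ increases with $S$. When the scale $j$ is fixed, $\Theta(S)$ denotes the sum of $\Theta_B$ over the $j$-blocks touching $S$.

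\begin{lemma}\label{lem:transfer}
Let $j\ge2$, $b_j\le1$ and $\tau\in[0,1]$. For every $(j-1)$-block $B$,
\[
\big|e^{I(B,\psi)-I(B,\psi+\tau\xi_j)}\big|\,W_j(B,\psi+\tau\xi_j)\le e^{4L^d}\,W_{j-1}(B,\psi)\,e^{-\frac12\cN_{j-1}(B,\psi)+Cb_j\Theta(B)} .
\]
\end{lemma}

\begin{proof}
The first factor replaces $\Re(\psi+\tau\xi_j)^p$ by $\Re\psi^p$ in the weight. By convexity, $\omega_j|x+y|^p\le\omega_{j-1}|x|^p+Cj^{2p}|y|^p$. For the two linear terms we use the triangle inequality, together with $a_j\ge2a_{j-1}$ and $a_jL^{-jr}\le\frac12a_{j-1}L^{-(j-1)r}$; this produces $-\frac12\cN_{j-1}$. What remains in the exponent is at most
\[
4L^d+Cj^{2p}\int_B|\Im\xi_j|^p+\cN_j(B,\xi_j).
\]
By \eqref{xi}, the support property of the modes and $\nu<\nu'$, the last two terms add up to at most $C(b_j^p+b_j)\Theta(B)$.
\end{proof}

\section{Renormalisation through polymer activities}\label{sec:rg}

Throughout this section $(\sigma,\mu)$ is admissible, and $[\,\cdot\,]_M$ denotes the truncation of a series in $\sigma$ to orders below $M$.

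\subsection{The renormalisation map}

An \emph{activity} at scale $j$ is a function $\kappa(Y,\psi)$ of a $j$-polymer and a field, which is entire in $\psi$ and depends only on $\psi|_{Y^+}$. We put $\hat\kappa(Y)=\sum_{Z\subset Y}\kappa(Z)$, so that $\kappa(Y)=\sum_{Z\subset Y}(-1)^{|Y\setminus Z|}\hat\kappa(Z)$. An activity is \emph{multiplicative} if it equals $1$ on $\emptyset$ and factorises over connected components. This holds for $\kappa$ if and only if it holds for $\hat\kappa$. The initial activity and the perturbative activities are
\[
\kappa_N(Y)=\prod_{B\in Y}\big(e^{I(B)-v(B)}-1\big),\qquad\kp_j(Y)=\prod_{B\in Y}\big([e^{I(B)-u_j(B)}]_M-1\big).
\]
A point lies in at most $2^d$ sets $B^+$. Hence Lemma \ref{lem:coef} and \eqref{Wlow} give, for $b_j\le1$,
\begin{equation}\label{kpt}
|\kp_j(Y)|\le(Cb_j)^{|Y|}W_j(Y^+).
\end{equation}

Fix $j\ge2$. For a $j$-polymer $Z$, let $\bar Z$ be the set of $(j-1)$-blocks touching $Z$. Then $Z^+\subset\bar Z$ and $|\bar Z|\le2^d|Z|$. Moreover,
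\begin{equation}\label{geom}
2|\bar Z|\le|Z|+2^{d+1}\qquad\text{if $Z$ is connected.}
\end{equation}
To see this, cut a walk covering $Z$ into at most $4|Z|/L+1$ pieces of at most $L/2$ blocks. Each piece touches at most $2^d$ blocks of scale $j-1$.

For a $(j-1)$-polymer $Y$, let $Y^\circ$ be the set of $j$-blocks $B$ with $\bar B\subset Y$. Let $u_j^Y$ be the density equal to $u_j$ on $Y^\circ$, to $\lambda1_\Omega\phi(x)^p$ on $Y\setminus Y^\circ$, and to $0$ elsewhere. Put $u_{j-1}^Y=\cR_{C_j}u_j^Y$, which also vanishes outside $Y$. We correct the boundary effects of this restriction by the factor
\[
\hat\pi(Y)=\prod_{B\in Y}\big(1+\varpi(B,Y)\big),\qquad1+\varpi(B,Y)=\big[e^{u_{j-1}^Y(B)-u_{j-1}(B)}\big]_M .
\]
Note that $\hat\pi(\Lambda)=1$. By \eqref{range} and the finite range of $C_j$, $\varpi(B,Y)$ depends only on $\psi|_{B^+}$ and on the blocks of $Y$ in $B^*$. The proof of \eqref{onestep} applies to $u_j^Y$, so $u_{j-1}^Y$ obeys the first bound of Lemma \ref{lem:coef}. Thus, for $b_j\le1$,
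\begin{equation}\label{varpi}
|\varpi(B,Y)|\le Cb_j\big(1+\cN_{j-1}(B^+)\big)^C .
\end{equation}

\begin{definition}
For an activity $\kappa$ at scale $j$, the activity $\bR\kappa$ at scale $j-1$ is given by
\[
\widehat{\bR\kappa}(Y,\psi)=\hat\pi(Y,\psi)\;\E_\mu\big[e^{I(Y,\psi)-I(Y,\psi+\xi_j)}\,\hat\kappa(Y^\circ,\psi+\xi_j)\big].
\]
We set $\kappa_{j-1}=\bR\kappa_j$.
\end{definition}

The map $\bR$ is linear. It preserves multiplicativity, because different components of $Y$ involve different modes. Taking $Y=\Lambda$ and iterating, we get
\begin{equation}\label{exact}
e^{-I(\Lambda,\psi)}\hat\kappa_j(\Lambda,\psi)=\E_\mu\exp\big(-v(\Lambda,\psi+\xi_{j+1}+\dots+\xi_N)\big).
\end{equation}
The convergence of these integrals is part of the estimates below.

\subsection{Estimates for one step}

For a $(j-1)$-block $B$, put $\Xi(B)=1+\cN_{j-1}(B^+,\psi)+\Theta(B)$. Bounded overlap gives, for every $k$,
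\begin{equation}\label{poly}
\prod_{B\in Y}\Xi(B)^k\le C_k^{|Y|}\exp\big(\tfrac14\cN_{j-1}(Y^+)+\tfrac\fc2\Theta(Y)\big).
\end{equation}
For small $b_j$, the terms $Cb_j\Theta(B)$ of Lemma \ref{lem:transfer}, summed over $B\in Y$, give at most $\frac\fc2\Theta(Y)$. Finally, by \eqref{Wlow},
\begin{equation}\label{absorb}
W_{j-1}(Y')\exp\big(-\tfrac12\cN_{j-1}(Y')+\tfrac12\cN_{j-1}(Y^+)\big)\le W_{j-1}(Y^+)\qquad(Y'\subset Y).
\end{equation}

\begin{lemma}\label{lem:lin}
There is $A_0$, depending only on $d$, with the following property. Let $a\in(0,1]$, and let $b_j$ be small enough in terms of $a$ and $M$. If $|\kappa(Z)|\le a^{|\bar Z|}W_j(Z^+)$ for all $Z$, then $|\bR\kappa(Y)|\le(A_0a)^{|Y|}W_{j-1}(Y^+)$ for all $Y$.
\end{lemma}

\begin{proof}
Write $\Delta(S)=I(S,\psi)-I(S,\psi+\xi_j)$. Since $Z\subset Y^\circ$ is equivalent to $\bar Z\subset Y$, we have
\[
\bR\kappa(Y)=\sum_{Y_1\cup Y_2=Y}\pi(Y_1)\,\tilde\kappa(Y_2),\qquad\tilde\kappa(Y)=\sum_{\bar Z\subset Y}\E_\mu\Big[\kappa(Z,\psi+\xi_j)\,e^{\Delta(\bar Z)}\prod_{B\in Y\setminus\bar Z}(e^{\Delta(B)}-1)\Big].
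\]
On $\bar Z$ we use $W_j(Z^+)\le W_j(\bar Z)$ and Lemma \ref{lem:transfer}. For $B\in Y\setminus\bar Z$, we write $e^{\Delta(B)}-1$ as an integral over $\tau\in[0,1]$. We then use $|\partial_\tau I(B,\psi+\tau\xi_j)|\le Cb_j\Xi(B)^p$, the bound $W_j\ge1$ and the same lemma. After \eqref{poly}, each such block carries a factor $Cb_j\le a$. There are at most $2^{L^d|Y|}$ polymers $Z$, and at most $(L+2)^d|Y|$ blocks of scale $j$ touch $Y$. So \eqref{int} gives
\[
|\tilde\kappa(Y)|\le(A_1a)^{|Y|}\,W_{j-1}(Y)\,e^{-\frac12\cN_{j-1}(Y)+\frac14\cN_{j-1}(Y^+)},\qquad A_1=(2e^4)^{L^d}e^{3(L+2)^d}.
\]

Next, $\hat\pi(Y)=\sum_S1_{S\subset Y}\prod_{B\in S}\varpi(B,Y)$. The term indexed by $S$ depends only on the blocks of $Y$ in $S^*$. It therefore contributes to $\pi(Y)$ only if $S\subset Y\subset S^*$, which forces $|S|\ge3^{-d}|Y|$. By \eqref{varpi},
\[
|\pi(Y)|\le3^{|Y|}(Cb_j)^{3^{-d}|Y|}e^{\frac14\cN_{j-1}(Y^+)}\le a^{|Y|}e^{\frac14\cN_{j-1}(Y^+)} .
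\]
There are $3^{|Y|}$ pairs $(Y_1,Y_2)$. By \eqref{absorb}, the lemma holds with $A_0=3A_1$.
\end{proof}

\begin{lemma}\label{lem:cons}
For small $b_j$ and all $Y$, we have $|\bR\kp_j(Y)-\kp_{j-1}(Y)|\le C^{|Y|}b_j^M\,W_{j-1}(Y^+)$.
\end{lemma}

\begin{proof}
By M\"obius inversion it suffices to prove the same bound for $\widehat{\bR\kp_j}(Y)-\hkp_{j-1}(Y)$. Let $\Psi(\tau)$ be this difference with $\sigma$ replaced by $\tau\sigma$ and $\xi_j$ by $\tau\xi_j$, keeping $\mu$ fixed.

Apart from $e^{I(Y,\psi)-I(Y,\psi+\tau\xi_j)}$, all factors in $\Psi$ are polynomials in $\tau$, and a bounded number of them is attached to each $B\in Y$. By Lemma \ref{lem:coef} and \eqref{xi}, these polynomials and $I(B,\psi+\tau\xi_j)$ are at most $C\Xi(B)^C$ on the complex disc $|\tau|\le1/b_j$. Their $l$-th derivatives on $[0,1]$ are thus at most $Cb_j^l\Xi(B)^C$. Differentiating $M$ times produces at most $(C|Y|)^M$ terms. Lemma \ref{lem:transfer}, \eqref{poly}, \eqref{int} and \eqref{absorb} justify differentiation under $\E_\mu$ and give
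\[
|\Psi^{(M)}(\tau)|\le C^{|Y|}b_j^M\,W_{j-1}(Y^+),\qquad\tau\in[0,1].
\]

It remains to show that $\Psi=O(\tau^M)$. The Taylor coefficient of order $l<M$ of the integrand is a continuous polynomial of degree at most $l$ in $\xi_j$. Its expansion in the modes converges absolutely, so by (A1) we may replace $\xi_j$ by $\sigma\zeta_j$ and $\E_\mu$ by $\E$. Modulo $\tau^M$ the truncations can be dropped, and the integrand becomes $\exp(I(Y,\psi)-u_j^Y(Y,\psi+\tau\sigma\zeta_j))$. By \eqref{semi}, its expectation is $\exp(I(Y)-u_{j-1}^Y(Y))$. Here \eqref{semi} is the cumulant formula, and it holds in powers of $\tau$ too because the $m$-th cumulant is $O(\tau^{2m-2})$. Multiplying by $\hat\pi(Y)\equiv\exp(u_{j-1}^Y(Y)-u_{j-1}(Y))$ gives $\exp(I(Y)-u_{j-1}(Y))\equiv\hkp_{j-1}(Y)$, as required.
\end{proof}

\subsection{The multiscale bound}

\begin{proposition}\label{prop:rg}
For every $A\ge A_0$ there are $M$ and $b_*>0$ such that the following holds. If $1\le j\le N$ and $b_j\le b_*$, then for all admissible pairs and all $j$-polymers $Z$,
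\[
|\kappa_j(Z,\psi)|\le A^{-|Z|}\,W_j(Z^+,\psi).
\]
\end{proposition}

\begin{proof}
Put $A'=A^{2^{d+1}}$, and choose $M$ so large that $L^{M\delta/2}\ge A'+2$. We prove by downward induction on $j$ that
\begin{equation}\label{ind}
|\kappa_j(Z)-\kp_j(Z)|\le b_j^{M/2}A^{-|Z|}W_j(Z^+)\qquad\text{for connected }Z\ne\emptyset .
\end{equation}
If $b_*$ is small, \eqref{ind} and \eqref{kpt} imply, for such $Z$,
\begin{equation}\label{small}
|\kappa_j(Z)|,\ |\kp_j(Z)|\le(2A')^{-1}A^{-|Z|}W_j(Z^+).
\end{equation}
The proposition then follows by multiplicativity, since different components have disjoint neighbourhoods.

Let $j=N$. By the second bound of Lemma \ref{lem:coef} and \eqref{Wlow}, $|e^{I(B)-v(B)}|\le2W_N(B)$ on the disc $|\sigma|\le cL^{N\delta}$. For $|\sigma|\le D$, Cauchy's estimate shows that $e^{I(B)-v(B)}$ is within $Cb_NW_N(B)$ of $1$, and within $Cb_N^MW_N(B)$ of its truncation. By telescoping, the left-hand side of \eqref{ind} is at most $|Z|\,Cb_N^M(Cb_N)^{|Z|-1}W_N(Z)$. This suffices for small $b_*$.

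Assume \eqref{ind} at a scale $j\ge2$, and let $Z$ have $k$ components. Telescoping, \eqref{small} and \eqref{geom} give
\[
|\kappa_j(Z)-\kp_j(Z)|\le k(2A')^{1-k}\,b_j^{M/2}A^{-|Z|}W_j(Z^+)\le A'b_j^{M/2}A^{-2|\bar Z|}W_j(Z^+).
\]
Lemma \ref{lem:lin} with $a=A^{-2}$ yields
\[
|\bR(\kappa_j-\kp_j)(Y)|\le A'b_j^{M/2}A^{-|Y|}W_{j-1}(Y^+).
\]
Next, let $C_1\ge1$ be the constant of Lemma \ref{lem:cons}, and take $a=A^{-3}C_1^{-1}$. For small $b_*$, \eqref{kpt} and Lemma \ref{lem:lin} bound both $\bR\kp_j(Y)$ and $\kp_{j-1}(Y)$ by $(Aa)^{|Y|}W_{j-1}(Y^+)$. Taking the geometric mean with Lemma \ref{lem:cons}, we get
\[
|\bR\kp_j(Y)-\kp_{j-1}(Y)|\le2b_j^{M/2}A^{-|Y|}W_{j-1}(Y^+).
\]
Since $(A'+2)b_j^{M/2}\le b_{j-1}^{M/2}$, the last two displays prove \eqref{ind} at scale $j-1$.
\end{proof}

From now on $A$ is a large constant depending only on $d$, and $M$, $b_*$ are given by the proposition. Its proof shows that, when $b_N\le b_*$,
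\begin{equation}\label{dom}
|e^{-v(\Lambda,\psi)}|\le C_{\eps,\ell}\,|e^{-I(\Lambda,\psi)}|\,W_N(\Lambda,\psi).
\end{equation}
Together with repeated use of Lemma \ref{lem:transfer}, this makes \eqref{exact} absolutely convergent whenever $b_j\le b_*$.

\section{Summation of the renormalised expansion}\label{sec:main}

\subsection{From uniform bounds to summability}

Let $\Sigma(\lambda_0)=\{0<|\lambda|<\lambda_0,\ |\arg\lambda|<p\theta\}$, on the Riemann surface of the logarithm. We call $f$ \emph{summable} on $\Sigma(\lambda_0)$, with constant $C$, if it is holomorphic there and, for some coefficients $f_n$,
\begin{equation}\label{gevrey}
\Big|f(\lambda)-\sum_{n<k}f_n\lambda^n\Big|\le C^{k+1}\,k!^{\,q}\,|\lambda|^k\qquad(k\ge0,\ \lambda\in\Sigma(\lambda_0)).
\end{equation}
The Nevanlinna--Sokal theorem \cite{Sok} states that a holomorphic function on a disc $\Re z^{-1}>R^{-1}$, whose $k$-th remainder is at most $C^{k+1}k!|z|^k$, equals its Borel sum throughout the disc. Since $p\theta>q\pi/2$, it applies to $f(z^q)$. So a summable function satisfies \eqref{borel} for $0<\lambda<\lambda_0$, and is determined by its coefficients. With Montel's theorem this gives the following lemma.

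\begin{lemma}\label{lem:limit}
If a sequence of functions is summable on $\Sigma(\lambda_0)$ with a common constant, and each coefficient converges, then the sequence converges locally uniformly. The limit is summable and depends only on the limiting coefficients.
\end{lemma}

We use two families of measures, indexed by $R\ge1$.
\begin{itemize}
\item For $|\arg\sigma|<\theta$, let $\mu_i^{\sigma,R}$ be $(2\pi)^{-1/2}e^{-t^2/2}dt$ on the contour made of $[-Ri,Ri]$ and the half-lines $\pm(Ri+\sigma^{-1}[0,\infty))$. Here $i\ge1$ is the mode index. Cauchy's theorem gives (A1). For $\sigma>0$ this measure is $\fg$.
\item Let $\mu_i^R$ be the restriction of $\fg$ to $[-Ri,Ri]$, plus the polynomial density of degree at most $M$ on $[-1,1]$ that restores (A1).
\end{itemize}

\begin{lemma}\label{lem:adm}
There is $R_0\ge1$, depending only on $\theta$ and $M$, with the following property. Let $R_0\le R\le R'$, let $\mu',\mu''\in\{\mu^{\sigma,R},\mu^R,\mu^{R'}\}$, and let $w\in\mathbb C$ with $|w|\le e^{\fc R^2}$. Then $(\sigma,\mu'+w(\mu''-\mu'))$ is admissible if $|\sigma|R'\le D$ or $|\sigma|^pR'^{\,p-2}\le D_0^p$.
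\end{lemma}

\begin{proof}
Condition (A1) is preserved by affine combinations. On the half-lines $t=\pm(Ri+y/\sigma)$ we have $\Re t^2\ge8\fc|t|^2$ and $|t|^2\ge(Ri)^2+|y/\sigma|^2$. The polynomial corrections are $O(e^{-3\fc(Ri)^2})$. Hence the $i$-th measure differs from $\fg|_{[-Ri,Ri]}$ by a measure $\eta_i$ with
\[
\int e^{\fc|t|^2}d|\eta_i|\le C(1+2|w|)\,e^{-3\fc(Ri)^2}\le2^{-i}
\]
if $R_0$ is large. The $i$-th factor in (A2) is then at most $\exp(3\fc\,i^{-2}+2^{-i})$, which proves (A2). On the supports, $|\Im\sigma t|\le|\sigma|\min(|t|,R'i)$, which proves (A3).
\end{proof}

Along these families, an integration $\E_\mu$ that is dominated as in \eqref{int}, locally uniformly in the parameters, preserves holomorphy in $(\sigma,w,\psi)$. With the parametrisation above, this is clear when all but finitely many modes are set to zero. The general case is a locally bounded pointwise limit of such integrals. This applies to all the activities and partition functions in this paper.

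\begin{proposition}\label{prop:gevrey}
Let $F(\sigma,\mu)$ be bounded by $C_0$ on admissible pairs, and holomorphic in $\sigma$ and $w$ along the families of Lemma \ref{lem:adm}. Suppose that $F(\lambda^{1/p},\fg)$ has an asymptotic expansion in integer powers of $\lambda$ as $\lambda\downarrow0$. Then it extends to a summable function on $\Sigma((D/R_0)^p)$, with a constant depending only on $C_0,D_0,p,\theta$ and $M$.
\end{proposition}

\begin{proof}
The extension is $f(\sigma)=F(\sigma,\mu^{\sigma,R_0})$, for $|\sigma|<D/R_0$ and $|\arg\sigma|<\theta$. For $m\ge1$, put
\[
R_m=R_0\sqrt m,\qquad r_m=D_0R_0^{-1}m^{-q/p},\qquad F_m(\sigma)=F(\sigma,\mu^{R_m}),
\]
and let $F_0=0$. By Lemma \ref{lem:adm}, $F_m$ is holomorphic in the full disc $|\sigma|<r_m$. In the part $|\arg\sigma|<\theta$ of this disc we have $f(\sigma)=F(\sigma,\mu^{\sigma,R_m})$, because both sides agree for $\sigma>0$. The Schwarz lemma in $w$ gives
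\[
|f-F_m|\le Ce^{-cm}\quad(|\sigma|<r_m,\ |\arg\sigma|<\theta),\qquad|F_m-F_{m-1}|\le Ce^{-cm}\quad(|\sigma|<r_m).
\]
Fix $k$, and let $T_m$ be the Taylor polynomial of $F_m-F_{m-1}$ of degree less than $pk$. Put $y_m=e^{-cm}(2|\sigma|/r_m)^{pk}$. Cauchy's estimates give
\[
|F_m-F_{m-1}-T_m|\le Cy_m\ \text{ if }2|\sigma|\le r_m,\qquad|T_m|\le Cy_m\ \text{ otherwise.}
\]
Let $m_0\ge0$ be the number of $m\ge1$ with $2|\sigma|\le r_m$. Then also $|f-F_{m_0}|\le Cy_{m_0+1}$. Therefore
\[
\Big|f(\sigma)-\sum_{m\ge1}T_m(\sigma)\Big|\le C\sum_{m\ge1}y_m\le C^{k+1}|\sigma|^{pk}\sum_{m\ge1}e^{-cm}m^{qk}\le C^{k+1}k!^{\,q}|\sigma|^{pk} .
\]
The sum $\sum T_m$ is a polynomial of degree less than $pk$. By uniqueness of asymptotic expansions on $\sigma>0$, it equals $\sum_{n<k}f_n\sigma^{pn}$.
\end{proof}

The assumption on the expansion holds for $\cZ_\eps$. Indeed, by \eqref{dom}, $|e^{-V_\eps(\varphi+X_\eps)}|\le C'\exp(C'\|X_\eps\|_{C^r})$ uniformly in $\lambda\in[0,D^p]$, with $C'$ depending on $\eps,\ell,D,\varphi$. So $\cZ_\eps(\cdot,\varphi)$ is smooth on this interval. By \eqref{semi}, its Taylor series at $0$ is $\exp(-\int u_0(x,\varphi)dx)$. We shall also use the Cameron--Martin formula
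\begin{equation}\label{CM}
\int e^{\phi(g)}\,d\mathbb P_{\eps,\ell,\lambda}(\phi)=e^{\frac12(g,Kg)}\,\frac{\cZ_\eps(\lambda,\rho_\eps*Kg)}{\cZ_\eps(\lambda,0)} .
\end{equation}

\subsection{The renormalised measure on a torus}

\begin{theorem}\label{thm:torus}
Assume \eqref{sub} and fix $\ell$.
\begin{enumerate}
\item[(i)] For every $\lambda_0>0$ there is $\eps_0>0$ such that $\cZ_\eps(\cdot,\varphi)$ extends to a summable function on $\Sigma(\lambda_0)$. The constant is uniform in $\eps\le\eps_0$ and in $\varphi$ in bounded subsets of $C^r(\Lambda,\mathbb C)$.
\item[(ii)] As $\eps\to0$, $\cZ_\eps(\lambda,\varphi)$ converges to a function $\cZ(\lambda,\varphi)$ that is independent of $\rho$ and holomorphic in $|\arg\lambda|<p\pi/4$. For every $\lambda>0$ it is given by \eqref{borel}, with $f_n$ the limits of the BPHZ renormalised coefficients.
\item[(iii)] For every $\lambda>0$ we have $\cZ(\lambda,0)>0$, and $\mathbb P_{\eps,\ell,\lambda}$ converges weakly on $\mathcal D'(\Lambda)$. The limit has Laplace transform $e^{(g,Kg)/2}\cZ(\lambda,Kg)/\cZ(\lambda,0)$.
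\end{enumerate}
\end{theorem}

\begin{proof}
(i) Take $D=R_0\lambda_0^{1/p}$. Let $J\ge1$ satisfy $b_J\le b_*$, and take $\eps_0$ so small that $N>J$. In this proof constants may depend on $D$, $J$ and $\ell$. Proposition \ref{prop:rg} gives
\[
|e^{-I(\Lambda,\psi)}\hat\kappa_J(\Lambda,\psi)|\le C\exp\big(C\|\Im\psi\|_\infty^p+C\|\psi\|_{C^r}\big).
\]
Insert $\psi=\sigma\varphi+\xi_1+\dots+\xi_J$. By \eqref{xi}, the exponent is at most
\[
C(1+\|\varphi\|_{C^r}^p)+C\sum_B\big(D_0^p\Theta_B+\Theta_B^{1/2}\big),
\]
where $B$ runs over the finitely many blocks of scales at most $J$. We now choose $D_0$ with $CD_0^p\le\fc/2$. Then \eqref{exact} and \eqref{int} bound \eqref{Zmu}, uniformly in $\eps$ and over admissible pairs. Proposition \ref{prop:gevrey} applies.

(ii) The coefficients converge by Proposition \ref{prop:pc}(i). We apply Lemma \ref{lem:limit}, and recall that $\lambda_0$ is arbitrary and that $\theta$ is arbitrarily close to $\pi/4$.

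(iii) Take $\sigma>0$ and $\mu_i=\fg$, and let $\psi$ be real with $\|\psi\|_{C^r}\le1$. Then $\kappa_J$ is real and $|\kappa_J(Z)|\le(e^{6\cdot2^d}/A)^{|Z|}$. For $B\in Y$,
\[
\hat\kappa_J(Y)=\hat\kappa_J(Y\setminus B)+\sum_{\substack{B\in Z\subset Y\\ Z\text{ connected}}}\kappa_J(Z)\,\hat\kappa_J(Y\setminus Z^*).
\]
We claim that $\hat\kappa_J(Y)\ge\frac12\hat\kappa_J(Y\setminus B)>0$. By induction on $|Y|$, we have $0<\hat\kappa_J(Y\setminus Z^*)\le2^{3^d|Z|}\hat\kappa_J(Y\setminus B)$. The claim follows once $\sum_{n\ge1}(9^d2^{3^d}e^{6\cdot2^d}/A)^n\le\frac12$, which is one of our conditions on $A$.

Thus \eqref{exact} at scale $J$, which is positive for all real $\psi$, is at least $c$ when $\|\psi\|_{C^r}\le1$. The field $\xi_1+\dots+\xi_J$ satisfies this bound when $|t_{B,i}|\le c\,i$ for all its modes. That event has a positive probability independent of $\eps$, so $\cZ(\lambda,0)>0$.

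By (i) and Cauchy's estimate, $\cZ_\eps$ is Lipschitz in $\varphi$ on bounded sets, uniformly in $\eps$. So \eqref{CM} converges for every smooth $g$. Cauchy's estimate also bounds the second moment of $\phi(g)$ by $C\|g\|_{C^r}^2$. This gives tightness in a Sobolev space of negative order, and the measures converge.
\end{proof}

\begin{remark}\label{rem:sharp}
Let $P(t)=t^p$, $2p\nu<d$ and $\ell=1$, so that only Wick ordering is needed. All diagrams are positive and $\inf K>0$. For even $n$, the coefficient $f_n$ of $\cZ(\lambda,0)$ is therefore at least $(\inf K)^{pn/2}\int H_p^n\,d\fg/n!\ge c^nn!^{\,q}$, where $H_p$ is the Hermite polynomial. So the exponent in \eqref{gevrey} is optimal for every $p$.
\end{remark}

\subsection{The infinite volume limit}

For small coupling we take $D_0=D$ with $b_1\le b_*$. It remains to integrate $\xi_1$, which has infinite range. In this subsection all blocks and polymers are of scale $1$.

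\begin{proposition}\label{prop:cluster}
There is $c_1>0$ such that the following holds for small $D$, uniformly in $\eps$ and $\ell$. For admissible pairs and $\|\varphi\|_{C^r}\le D^{-1/2}$,
\[
\cZ_\eps(\sigma,\mu,\varphi)=\exp\sum_{T\ne\emptyset}\mathcal E(T,\varphi),\qquad\sup_B\sum_{T\ni B}|\mathcal E(T,\varphi)|\,e^{c_1\diam T}\le1 .
\]
Each $\mathcal E(T,\varphi)$ depends only on $\varphi|_T$, and is holomorphic in $\varphi$, $\sigma$ and $w$.
\end{proposition}

\begin{proof}
We have $e^{-I(\Lambda)}\hat\kappa_1(\Lambda)=\sum_YG(Y)$, where
\[
G(Y)=\sum_{Z^*\subset Y}\kappa_1(Z)\,e^{-I(Z^*)}\prod_{B\in Y\setminus Z^*}(e^{-I(B)}-1)
\]
is multiplicative and depends only on $\psi|_Y$. Let $\eta>0$ be a small constant depending only on $d$, fixed below, and require $A\ge(2e^4/\eta)^{3^d}$. Put $x_B=\|\Im\psi\|_{L^\infty(B)}^p+\|\psi\|_{C^r(B)}$. Proposition \ref{prop:rg} gives $|\kappa_1(Z)e^{-I(Z^*)}|\le\prod_{B\in Z^*}\frac\eta2e^{Cx_B}$. Also $|e^{-I(B)}-1|\le x_B^pe^{\omega x_B}\le\frac\eta2e^{Cx_B}$. Hence
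\begin{equation}\label{G}
|G(Y,\psi)|\le\eta^{|Y|}\exp\Big(C\sum_{B\in Y}x_B\Big).
\end{equation}

For connected $Y$ and $S\supset Y^*$, set
\[
G(Y,S)=\sum_{Y^*\subset S'\subset S}(-1)^{|S\setminus S'|}\,G\Big(Y,\sigma\varphi+\sum_{B\in S'}\xi_B\Big).
\]
This depends only on the modes of $S$, and $\sum_SG(Y,S)=G(Y,\sigma\varphi+\xi_1)$. To bound it, multiply $\xi_B$ by a complex variable $y_B$ for each $B\in S\setminus Y^*$. If an entire function $g$ is bounded by $1$ on $\{1\}\cup\{|y|\le\varrho\}$, then $|g(1)-g(0)|\le2/\varrho$. This is trivial for $\varrho\le1$, and is the Schwarz lemma otherwise. We apply this in each variable with
\[
\varrho_B=(D\Theta_B)^{-1/2}e^{c\dist(B,Y)/2},
\]
where $c$ is the constant of \eqref{xi}. The terms with $|y_B|\le\varrho_B$, together with $\sigma\varphi$, have $C^r(Y)$ norm at most $CD^{1/2}$. The other terms are bounded by \eqref{xi}. We insert this in \eqref{G}, and use $y\le e^{y^2}$ with $y=2D^{1/4}\Theta_B^{1/2}e^{-c\dist(B,Y)/4}$. For small $D$ the result is
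\begin{gather*}
|G(Y,S)|\le k(Y,S)\exp\Big(CD^{1/2}\sum_{B\in S}\Theta_B\sum_{B'\in Y}e^{-c\dist(B,B')/2}\Big),\\
k(Y,S)=(e\eta)^{|Y|}\prod_{B\in S\setminus Y^*}D^{1/4}e^{-c\dist(B,Y)/4} .
\end{gather*}

Now $\cZ_\eps$ is the sum of $\E_\mu\prod_lG(Y_l,S_l)$ over families of pairs in which the $Y_l$ are connected and do not touch one another. Call two pairs linked if their sets $S$ share a block. Let $H(T)$ be the sum restricted to families that are connected for this relation and have $\bigcup S_l=T$. As $S_l\supset Y_l^*$, the polymers $Y_l$ of unlinked pairs never touch. By factorisation, $\cZ_\eps$ is the sum of $\prod H(T_m)$ over all families of non-empty polymers $T_m$ without common blocks.

Since the $Y_l$ are disjoint, for small $D$ the exponentials above multiply to at most $\exp(\fc\sum_{B\in T}\Theta_B)$. By \eqref{int}, a family contributes at most $\prod_lk(Y_l,S_l)e^{3|S_l|}$ to $|H(T)|$. Put $c_1=\min(1,c/16)$ and $k'(Y,S)=k(Y,S)e^{4|S|+c_1\diam S}$. We have $\diam S\le|S|+2\sum_{B\in S\setminus Y^*}\dist(B,Y)$. Summing first over $S$ and then over $Y$ gives, for small $D$ and every block $B$,
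\[
\sum_{(Y,S):\,S\ni B}k'(Y,S)\,e^{|S|}\le(3^d+1)\sum_{n\ge1}\big(9^de^{2+6\cdot3^d}\eta\big)^n\le1,
\]
where the last inequality fixes $\eta$.

It follows that the sum of $\prod k'$ over trees of linked pairs with root $(Y,S)$ is at most $k'(Y,S)e^{|S|}$. Indeed, by induction on the depth, the branches contribute at most $\exp\sum k'(Y',S')e^{|S'|}\le e^{|S|}$, where the sum is over pairs linked to the root. Every connected family has a spanning tree, so
\[
\sup_B\sum_{T\ni B}|H(T)|\,e^{|T|+c_1\diam T}\le1 .
\]
Under this condition, the theorem of Koteck\'y and Preiss \cite{KP} writes $\cZ_\eps$ as the exponential of a sum over clusters of polymers. Each term is holomorphic in the activities of its cluster. The terms whose cluster covers a given block have total modulus at most $1$, even after multiplication by $\exp(c_1\sum\diam T_m)$. We let $\mathcal E(T,\varphi)$ be the sum over the clusters with union $T$.
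\end{proof}

For a function $\varphi$ on $\R^d$, let $\tn\varphi=\sum_B\|\varphi\|_{C^r(B)}$, and identify $\varphi$ with its periodisation on $\Lambda$. We view $\mathbb P_{\eps,\ell,\lambda}$ as a measure on periodic elements of $\mathcal S'(\R^d)$.

\begin{theorem}\label{thm:plane}
Assume \eqref{sub}. There is $\lambda_0>0$ such that the following holds.
\begin{enumerate}
\item[(i)] The functions $\ell^{-d}\log\cZ_\eps(\lambda,0)$ and $\cW_\eps(\lambda,\varphi)=\log(\cZ_\eps(\lambda,\varphi)/\cZ_\eps(\lambda,0))$ extend to summable functions on $\Sigma(\lambda_0)$, uniformly in small $\eps$, in $\ell$ and in $\tn\varphi<1$. They converge to summable limits as $\eps\to0$, both for fixed $\ell$ and for $\ell\to\infty$ at any rate.
\item[(ii)] For $0<\lambda<\lambda_0$, $\mathbb P_{\eps,\ell,\lambda}$ converges weakly on $\mathcal S'(\R^d)$ as $\eps\to0$ and $\ell\to\infty$. The limit $\mathbb P_\lambda$ is Euclidean invariant and non-Gaussian. Its cumulants are the sums \eqref{borel} of their BPHZ series, and its $n$-th moment is at most $n!\prod_l\|g_l\|$ for some Schwartz norm.
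\item[(iii)] There is $m>0$ such that, for $g_1,\dots,g_n\in C_c^\infty(\R^d)$ and $1\le k<n$, the joint cumulant of $\phi(g_1),\dots,\phi(g_k),\phi(g_{k+1}(\cdot-x)),\dots,\phi(g_n(\cdot-x))$ under $\mathbb P_\lambda$ is $O(e^{-m|x|})$.
\item[(iv)] If $s\le1$, then $\mathbb P_\lambda$ is reflection positive.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) For admissible pairs, Proposition \ref{prop:cluster} gives $|\ell^{-d}\log\cZ_\eps|\le L^d$. It also shows that changing $\varphi$ inside one set $B^+$ changes $\log\cZ_\eps$ by at most $2\cdot3^d$. Write $\varphi=\sum_B\varphi_B$ with a smooth partition of unity subordinate to the sets $B^+$, and add the pieces one at a time. By the Schwarz lemma, each piece changes $\log\cZ_\eps$ by at most $C\|\varphi_B\|_{C^r}$. So $|\cW_\eps|\le C$ for $\tn\varphi<1$, and Proposition \ref{prop:gevrey} gives summability.

Proposition \ref{prop:pc} and Lemma \ref{lem:limit} give the convergence of $\ell^{-d}\log\cZ_\eps(\lambda,0)$, and that of $\cW_\eps$ for compactly supported $\varphi$. By Cauchy's estimate, $\cW_\eps$ is locally Lipschitz for $\tn\cdot$, uniformly in $\eps$ and $\ell$. So the convergence extends to all $\tn\varphi<1$. Let $\cW$ be the limit for $\ell\to\infty$.

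(ii) For $g\in\mathcal S(\R^d)$ we have $\tn{\rho_\eps*Kg-Kg}\to0$. Hence \eqref{CM} is uniformly bounded for complex $g$ in a ball of a Schwartz norm, and converges there to $\exp(\frac12(g,Kg)+\cW(\lambda,Kg))$. Cauchy's formula gives the moment bound, hence tightness and convergence. It also gives the summability of the cumulants.

For compactly supported $\varphi$, the coefficients of $\cW$ are Euclidean invariant by Proposition \ref{prop:pc}(ii). They determine $\cW$, so $\mathbb P_\lambda$ is invariant. Since $u_0^1=P(\phi(x))$, the $p$-th cumulant of $\phi(g)$ is $-\lambda\,p!\int(Kg)^p+O(\lambda^2)$. After decreasing $\lambda_0$, it is non-zero for some $g$.

(iii) Let $\varphi_1,\varphi_2$ be small for $\tn\cdot$, and supported in the balls of radius $|x|/3$ around $0$ and $x$. Only polymers meeting both balls contribute to $\cW_\eps(\varphi_1+\varphi_2)-\cW_\eps(\varphi_1)-\cW_\eps(\varphi_2)$. So Proposition \ref{prop:cluster} gives
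\[
|\cW(\varphi_1+\varphi_2)-\cW(\varphi_1)-\cW(\varphi_2)|\le C(1+|x|)^de^{-c_1|x|/3} .
\]
Now take $\varphi_1=\sum_{l\le k}y_lKg_l$ and $\varphi_2=\sum_{l>k}y_lKg_l(\cdot-x)$ with small complex $y_l$. The kernel $K$ decays exponentially, so cutting these functions off to the two balls changes them by $O(e^{-c|x|})$ in $\tn\cdot$. As $\cW$ is locally Lipschitz, the same combination is still exponentially small. Its derivative $\partial_{y_1}\cdots\partial_{y_n}$ at $0$ is the cumulant, up to an exponentially small Gaussian term when $n=2$.

(iv) All the above applies to the domain \eqref{slab}. By Proposition \ref{prop:pc}(ii) and Lemma \ref{lem:limit}, the corresponding measures have the same limit $\mathbb P_\lambda$. Let $\mathsf r$ be the reflection $x_1\mapsto-x_1$. The density $v$ is local, reflection covariant and vanishes outside $\Omega$. Therefore $V_\eps(\rho_\eps*\phi)=V^+(\phi)+V^+(\mathsf r\phi)$, where $V^+$ is real and depends only on $\phi$ in $\{0<x_1<\ell/2\}$.

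The covariances $(a-\Delta)^{-1}$, $a>0$, are reflection positive on the torus \cite{GJ}. For $s<1$, so is
\[
K=\frac{\sin\pi s}\pi\int_0^\infty a^{-s}(1+a-\Delta)^{-1}\,da .
\]
Let $F$ be a bounded continuous function of finitely many $\phi(g_l)$, with $g_l$ compactly supported in $\{x_1>0\}$. We apply the reflection positivity of $X$ to $F\min(e^{-V^+},k)$ and let $k\to\infty$. This shows that $\overline{F(\mathsf r\phi)}F(\phi)$ has non-negative expectation under the approximating measures once $\ell$ is large. The inequality passes to the limit.
\end{proof}

\section{Example: Summation of the $\Phi^4$ expansion}\label{sec:ex}

Let $P(t)=t^4$ and $d/4<s\le d/2$, so that $q=1$. For $d\le4$ and $\ell=1$, Proposition \ref{prop:BH} applies to this whole range, because $6\nu<3d/2\le d+2$. A diagram with $n$ quartic vertices has degree $n(4s-d)-d$ if it has no legs, and $n(4s-d)-2s$ if it has two. Thus
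\[
V_\eps(\phi)=\int\big(\lambda\,{:}\phi^4{:}+\gamma_2\,{:}\phi^2{:}+\gamma_0\big),
\]
where $\gamma_2$ and $\gamma_0$ are the polynomials in $\lambda$ given by \cite{BH}. Their degrees are at most $2s/(4s-d)$ and $d/(4s-d)$. By Theorem \ref{thm:torus}, $\cZ(\lambda,0)$ is holomorphic in $\mathbb C\setminus(-\infty,0]$. By Theorem \ref{thm:plane}(i), the formal identity \eqref{BHthm} becomes, for small $\lambda>0$,
\[
\lim_{\eps\to0}\log\E\,e^{-V_\eps(X_\eps)}=\int_0^\infty e^{-t}\,\mathcal B(\lambda t)\,dt,\qquad\mathcal B(t)=\sum_{n\ge2}\frac{(-t)^n}{n!^2}\,\lim_{\eps\to0}\Pi\hat Mz_4^n .
\]

For $d=3$ and $s=1$, the counterterms computed in \cite{BK,BH} are
\[
\gamma_2=8\lambda^2\,\Pi z_3^2,\qquad\gamma_0=\frac{\lambda^2}2\,\Pi z_4^2-\frac{\lambda^3}6\,\Pi z_4^3,
\]
and we recover the Borel summability of $\Phi^4_3$, first proved in \cite{MS}. For $d=3$ and $3/4<s<1$ we obtain all the fractional models between $\Phi^4_3$ and criticality, whose formal renormalisation is the subject of \cite{BKT}. At weak coupling, Theorem \ref{thm:plane} gives them a limit on $\R^3$ that is rotation invariant, reflection positive and exponentially clustering. For $d=2$, it gives exponential clustering for all $s>1/2$, whereas \cite{DG} treats $2/3<s\le1$ with a lattice cut-off.

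Finally, for $d=5$ and $5/4<s\le4/3$, the multi-index $z_3^2$ has degree $6s-10\le-2$. Definition \ref{def:v} then adds a counterterm in $|\nabla\phi|^2$, which lies outside the setting of \cite{BH}. Both theorems apply unchanged.

\begin{thebibliography}{99}
\bibitem{ADC} M.~Aizenman, H.~Duminil-Copin. \emph{Marginal triviality of the scaling limits of critical 4D Ising and $\phi^4_4$ models.} Ann. of Math. \textbf{194}, (2021), 163--235.
\bibitem{Bau} R.~Bauerschmidt. \emph{A simple method for finite range decomposition of quadratic forms and Gaussian fields.} Probab. Theory Related Fields \textbf{157}, (2013), 817--845.
\bibitem{BCG} G.~Benfatto, M.~Cassandro, G.~Gallavotti, F.~Nicol\`o, E.~Olivieri, E.~Presutti, E.~Scacciatelli. \emph{Ultraviolet stability in Euclidean scalar field theories.} Comm. Math. Phys. \textbf{71}, (1980), 95--130.
\bibitem{BK} N.~Berglund, T.~Klose. \emph{Perturbation theory for the $\Phi^4_3$ measure, revisited with Hopf algebras.} arXiv:2207.08555.
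\bibitem{BKT} N.~Berglund, T.~Klose, N.~Tapia. \emph{Perturbative renormalisation of the $\Phi^4_{4-\eps}$ model via generalized Wick maps.} arXiv:2507.03820.
\bibitem{BH} Y.~Bruned, Y.~Hou. \emph{Renormalising Feynman diagrams with multi-indices.} arXiv preprint, January 2025.
\bibitem{BLM} Y.~Bruned, P.~Laubie, A.~Minguella. \emph{On the equivalence between the Polchinski flow and the Connes--Kreimer approaches to perturbative renormalisation.} arXiv:2608.31049.
\bibitem{Bry} D.~Brydges. \emph{Lectures on the renormalisation group.} In Statistical Mechanics, IAS/Park City Math. Ser. \textbf{16}, Amer. Math. Soc., 2009.
\bibitem{BDH} D.~Brydges, J.~Dimock, T.~Hurd. \emph{The short distance behavior of $(\phi^4)_3$.} Comm. Math. Phys. \textbf{172}, (1995), 143--186.
\bibitem{BY} D.~Brydges, H.-T.~Yau. \emph{Grad $\phi$ perturbations of massless Gaussian fields.} Comm. Math. Phys. \textbf{129}, (1990), 351--392.
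\bibitem{CMW} A.~Chandra, A.~Moinat, H.~Weber. \emph{A priori bounds for the $\Phi^4$ equation in the full sub-critical regime.} Arch. Ration. Mech. Anal. \textbf{247}, (2023).
\bibitem{CK} A.~Connes, D.~Kreimer. \emph{Renormalization in quantum field theory and the Riemann--Hilbert problem I.} Comm. Math. Phys. \textbf{210}, (2000), 249--273.
\bibitem{DG} P.~Duch, M.~Gubinelli. \emph{Mass gap for the fractional $\Phi^4_2$ model.} arXiv:2611.17119.
\bibitem{DGR} P.~Duch, M.~Gubinelli, P.~Rinaldi. \emph{Parabolic stochastic quantisation of the fractional $\Phi^4_3$ model in the full subcritical regime.} arXiv:2303.18112.
\bibitem{EMS} J.-P.~Eckmann, J.~Magnen, R.~S\'en\'eor. \emph{Decay properties and Borel summability for the Schwinger functions in $P(\Phi)_2$ theories.} Comm. Math. Phys. \textbf{39}, (1975), 251--271.
\bibitem{GJ} J.~Glimm, A.~Jaffe. \emph{Quantum Physics: A Functional Integral Point of View.} Second edition, Springer, 1987.
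\bibitem{Hai} M.~Hairer. \emph{An analyst's take on the BPHZ theorem.} In Computation and Combinatorics in Dynamics, Stochastics and Control, Springer, 2018, 429--476.
\bibitem{KP} R.~Koteck\'y, D.~Preiss. \emph{Cluster expansion for abstract polymer models.} Comm. Math. Phys. \textbf{103}, (1986), 491--498.
\bibitem{MS} J.~Magnen, R.~S\'en\'eor. \emph{Phase space cell expansion and Borel summability for the Euclidean $\phi^4_3$ theory.} Comm. Math. Phys. \textbf{56}, (1977), 237--276.
\bibitem{Nir} L.~Nirenberg. \emph{On elliptic partial differential equations.} Ann. Scuola Norm. Sup. Pisa \textbf{13}, (1959), 115--162.
\bibitem{Pol} J.~Polchinski. \emph{Renormalization and effective Lagrangians.} Nuclear Phys. B \textbf{231}, (1984), 269--295.
\bibitem{Sok} A.~Sokal. \emph{An improvement of Watson's theorem on Borel summability.} J. Math. Phys. \textbf{21}, (1980), 261--263.
\end{thebibliography}

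\end{document}
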